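# Smooth strictly ergodic diffeomorphisms with positive entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge4$ and $h>0$ we construct a minimal, uniquely ergodic $C^\infty$ diffeomorphism of $\mathbb T^d$ with topological entropy $h$. This answers a question of Herman and Katok. We also construct minimal $C^\infty$ diffeomorphisms with positive entropy in dimension three, the lowest possible dimension.

## 1. Introduction

A homeomorphism of a compact space is *strictly ergodic* if it is minimal and has exactly one invariant probability measure. Herman asked whether, for diffeomorphisms, positive topological entropy is compatible with minimality, or with strict ergodicity [K1, p. 141]. Katok expected that smooth uniquely ergodic systems have zero entropy in every dimension [K2].

### Previous results

- Strictly ergodic systems with positive entropy exist among subshifts (Hahn–Katznelson [HK], Grillenberger [G]) and among homeomorphisms of manifolds (Béguin–Crovisier–Le Roux [BCL]).
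- Katok [K1] proved that a $C^{1+\alpha}$ surface diffeomorphism with positive entropy is neither minimal nor uniquely ergodic.
- Herman [H] constructed a minimal analytic diffeomorphism with positive entropy on a four-manifold. It has invariant measures of zero entropy, so it is not uniquely ergodic (see [S]).
- Sun [S] proved that a smooth skew product with positive entropy, a zero-entropy base and two-dimensional fibres is never uniquely ergodic.
- Lin and Tian [LT] recently disproved Katok's intermediate entropy conjecture. On every closed manifold of dimension at least three, they construct $C^\infty$ diffeomorphisms whose set of ergodic entropies is $\{0,h\}$. These maps have an open set of fixed points, so they are neither transitive nor uniquely ergodic.

To my knowledge, no smooth uniquely ergodic diffeomorphism with positive entropy was known in any dimension, and no smooth minimal one was known in dimension three.

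### New results

Write $\mathbb T=\mathbb R/\mathbb Z$.

**Theorem A.** *Let $N$ be a closed connected manifold of dimension at least $3$, and let $h>0$. There is a strictly ergodic $C^\infty$ diffeomorphism $f$ of $\mathbb T\times N$, isotopic to the identity, with $h_{\rm top}(f)=h$.*

**Theorem B.** *Let $N$ be a closed connected surface, and let $h>0$. There is a minimal $C^\infty$ diffeomorphism $f$ of $\mathbb T\times N$, isotopic to the identity, with $h_{\rm top}(f)\ge h$.*

In Theorem A the set of entropies of invariant measures is $\{h\}$. Thus a smooth diffeomorphism need not have any invariant measure of zero entropy. Suspending $f$ gives strictly ergodic $C^\infty$ flows with positive entropy on $\mathbb T^d$ for all $d\ge5$.

The dimension in Theorem B is optimal by Katok's theorem. Our maps are skew products over circle diffeomorphisms, and within this class the dimension in Theorem A is optimal by Sun's theorem. We do not decide whether a general three-dimensional diffeomorphism with positive entropy can be uniquely ergodic.

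### The method

The starting point is the idea of Iommi, Jordan and Todd [IJT] to induce to a full shift and treat the roof function as a free parameter. Through the formulas of Kac and Abramov, the roof determines the entropy and decides which invariant measures are finite. Changing it can turn recurrence into transience. We use this idea, though none of the theorems of [IJT], at infinitely many scales.

At each stage the base is periodic, of period $q$. Over two of its orbits, called *gates*, the return maps are $F$ and $F^{-1}$, where $F$ contains a full shift on $m$ symbols. This gives entropy $(\log m)/q$. We let the base drift with a small speed $v$. If $v$ vanishes exactly at the gates, the passage time $\int d\theta/v$ is infinite and all other base orbits are transient. If the passage through each gate instead takes a large finite number $T$ of returns, all invariant measures are close to measures carried by the gates.

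We then induce again. We arrange that the new return map is exactly $F^{-T}F^T=\mathrm{id}$ over an interval. Inserting two small shears, of size independent of $T$, produces a full shift on about $m^{2T}$ symbols with return time about $2qT$. So almost no entropy is lost. Finally, a drift in a third fibre direction removes the statistically atypical orbits, and the process can be repeated.

Several other ideas are borrowed. Approximation by periodic systems is due to Anosov–Katok [AK] and Fathi–Herman [FH], and concatenation of typical words to [HK, G]. Cancelling a motion by its mirror image goes back to Wilson [W]. Removing measures by a monotone drift is the mechanism of [LT]. Section 3 adapts the method of Berger, Gourmelon and Helfter [BGH] to skew products.

## 2. Conventions

Smooth means $C^\infty$, and spaces of smooth maps carry the $C^\infty$ topology. Intervals have nonempty interior.

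Fix a closed connected Riemannian manifold $N$ of dimension $k\ge2$. Let $G$ be the group of its diffeomorphisms that are smoothly isotopic to the identity. The time-one map of a vector field $Z$ is written $e^Z$.

Embed $N$ in a Euclidean space. For a smooth family $A:\theta\mapsto A_\theta\in G$, let $\|A-\mathrm{id}\|_\ell$ be the $C^\ell$ norm of $(\theta,z)\mapsto A_\theta z-z$. We take $C^\ell$ norms to be suprema over points and derivatives. Hence perturbations on disjoint intervals can be combined without increasing the largest norm.

Let $\mathcal S$ be the group of smooth skew products
$$f(\theta,z)=(r(\theta),A_\theta z),\qquad r\in\mathrm{Diff}^\infty_+(\mathbb T),\quad A:\mathbb T\to G .$$
It is closed in $\mathrm{Diff}^\infty(\mathbb T\times N)$, and so is completely metrizable.

On probability measures on a compact Riemannian manifold we use the distance
$$d(\mu,\mu')=\sup\Big\{\int\phi\,d\mu-\int\phi\,d\mu' : \phi\text{ is 1-Lipschitz}\Big\}.$$
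It is convex and induces the weak\* topology. The set of $f$-invariant probability measures is $\mathcal M(f)$.

Besides the variational principle and Denjoy's theorem, we use three facts about smooth diffeomorphisms of a closed manifold.

- **(S1)** The function $f\mapsto h_{\rm top}(f)$ is upper semicontinuous in the $C^\infty$ topology (Yomdin [Y], Newhouse [N]).
- **(S2)** The function $f\mapsto\operatorname{diam}\mathcal M(f)$ is upper semicontinuous. Indeed, if $f_n\to f$, then limits of $f_n$-invariant measures are $f$-invariant.
- **(S3)** For an open set $C$, the condition that every orbit meets $C$ is open in $f$. Indeed, it says that finitely many iterates of $C$ cover the manifold.

## 3. Prescribing a holonomy by slowing down

A *clock* on a compact interval $J$ is a smooth map $\vartheta:J\to\mathbb R/\mathbb Z$ with $\vartheta'>0$. Its *speed* is $v=1/\vartheta'$, and $\vartheta(\theta)$ is the *phase* of $\theta$. A *$c$-clock* is a clock of constant speed $c$.

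A *modification* of a clock $\vartheta_0$ is a pair $(\vartheta,P)$, where $\vartheta$ is a clock, $P:J\to G$ is smooth, and $\vartheta=\vartheta_0$ and $P=\mathrm{id}$ near $\partial J$. It is *$(\ell,\varepsilon)$-small* if $\|1/\vartheta'\|_\ell<\varepsilon$ and $\|P-\mathrm{id}\|_\ell<\varepsilon$. Its *holonomy* at phase $u$ is
$$\operatorname{Hol}(u)=P_{\theta_n}\cdots P_{\theta_1},$$
where $\theta_1<\dots<\theta_n$ are the points of $J$ with phase $u$.

Put $\Delta=[-\frac14,\frac14]$ and $\widehat\Delta=[-\frac13,\frac13]$. Let $\mathcal P$ be the topological group of smooth maps $\widehat\Delta\to G$.

**Lemma 1.** *For all $J,\ell,\varepsilon$ there is $c_0>0$ with the following property. For every $c<c_0$, every $c$-clock on $J$ and every $C\in\mathcal P$, there is an $(\ell,\varepsilon)$-small modification with $\operatorname{Hol}=C$ on $\Delta$.*

It will be essential that $c_0$ does not depend on $C$.

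*Proof.* Let $\mathcal R$ be the set of $C\in\mathcal P$ for which the assertion holds for all $J,\ell,\varepsilon$, with a threshold $c_0$ that may depend on $C$.

**Step 1: the threshold can be chosen independently of $C\in\mathcal R$.** Fix a compact interval $J'\subset\operatorname{int}J$ and a smooth $\beta:J\to[0,1]$ that equals $1$ on $J'$ and $0$ near $\partial J$. Put $c_0=\varepsilon/(1+\|\beta\|_\ell)$. For $0<c_1<c<c_0$, the function $v=c-(c-c_1)\beta$ is positive and satisfies $\|v\|_\ell<\varepsilon$.

The delay $\int_J(1/v-1/c)$ is continuous in $c_1$ and tends to infinity as $c_1\to0$. It is therefore an integer for arbitrarily small $c_1$. For such $c_1$, the function $v$ is the speed of a clock that agrees with the given one near $\partial J$ and is a $c_1$-clock on $J'$. Choose such a $c_1$ below the threshold for $(C,J',\ell,\varepsilon)$, and modify this clock on $J'$.

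It remains to prove that $\mathcal R=\mathcal P$.

**Step 2: products and constants.** Splitting $J$ in two shows that $\mathcal R$ is closed under products.

If $C$ is constant, choose a smooth path $\Gamma:\mathbb R\to G$ from $\mathrm{id}$ to $C$ that is locally constant outside a compact subset of $\operatorname{int}J$. Keep the clock and put $P_\theta=\Gamma(\theta+c)\Gamma(\theta)^{-1}$. This tends to $\mathrm{id}$ as $c\to0$, and for small $c$ its holonomy telescopes to $C$. So constants belong to $\mathcal R$.

**Step 3: if $C=R_nE_nR_n'$ with $R_n,R_n'\in\mathcal R$ and $E_n\to\mathrm{id}$, then $C\in\mathcal R$.** Split $J$ into thirds. Take $c$ below the uniform thresholds of the two outer thirds. Take it also so small that the interior of the middle third contains an interval $a+c\widehat\Delta$, where $a$ has phase zero.

Fix a smooth function $\kappa$ supported in $\operatorname{int}\widehat\Delta$ and equal to $1$ on $\Delta$. Using the Riemannian exponential map, put
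$$P_{a+cu}(z)=\exp_z\big(\kappa(u)\exp_z^{-1}(E_n(u)z)\big),\qquad u\in\widehat\Delta .$$
Since $c$ is fixed, for large $n$ this defines a small modification on the middle third, with holonomy $E_n$ on $\Delta$. Realize $R_n'$ on the first third and $R_n$ on the last.

In particular $\mathcal R$ is closed: if $R_n\to C$, write $C=R_n(R_n^{-1}C)$.

**Step 4: contractible vector fields.** Call a vector field $Y$ *contractible* if $g_*Y=Y/2$ for some $g\in G$. For such a $Y$ and any $\phi\in C^\infty(\widehat\Delta)$,
$$e^{\phi(u)Y}=g^{-n}e^{2^{-n}\phi(u)Y}g^n .$$
By Steps 2 and 3, the path $u\mapsto e^{\phi(u)Y}$ belongs to $\mathcal R$.

Nonzero contractible fields exist. Take an increasing diffeomorphism $t:(0,1)\to\mathbb R$ equal to $-e^{1/x}$ near $0$ and to $e^{1/(1-x)}$ near $1$. The field $Y_0=\partial_t$ extends smoothly by zero to $\mathbb R$. The field $t\partial_t$ equals $-x^2\partial_x$ near $0$ and $(1-x)^2\partial_x$ near $1$, so it extends to a compactly supported field $X_0$ on $\mathbb R$. The time $-\log2$ map of $X_0$ sends $Y_0$ to $Y_0/2$. In a chart $\mathbb R\times\mathbb R^{k-1}$, multiply $Y_0$ by a bump function of the second variable, and multiply $X_0$ by one that equals $1$ on the support of the first. This gives a nonzero contractible field on $N$.

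Let $\mathfrak a$ be the closed linear span of the contractible fields. It is invariant under $G$. Differentiating along flows shows that it is an ideal in the Lie algebra of vector fields. Since $G$ is transitive on nonzero tangent vectors, $\mathfrak a$ contains a frame near each point.

Suppose $Y\in\mathfrak a$ is nonzero at a point. Choose $s\in C^\infty(N)$ with $Ys=1$ on a neighbourhood $O$ of that point. Then $Y'=[Y,\frac12s^2Y]$ belongs to $\mathfrak a$ and equals $sY$ on $O$. For every function $\phi$ supported in $O$,
$$2\phi Y=[Y,\phi sY]+[\phi Y,Y']\in\mathfrak a .$$
By a partition of unity, $\mathfrak a$ contains all vector fields.

**Step 5: conclusion.** Consider the smooth families of vector fields $(Z_u)_{u\in\widehat\Delta}$ such that $u\mapsto e^{\tau Z_u}$ belongs to $\mathcal R$ for every real $\tau$. They form a closed set. They also form a linear space, by the formula $e^{X+Y}=\lim(e^{X/n}e^{Y/n})^n$. By Step 4 and polynomial approximation in $u$, this space contains every smooth family.

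Given $C\in\mathcal P$, let $Z_{u,\tau}$ be the time-dependent field generating the isotopy $\tau\mapsto C(\tau u)C(0)^{-1}$, $0\le\tau\le1$. Then
$$C(u)=\lim_{n\to\infty}e^{Z_{u,(n-1)/n}/n}\cdots e^{Z_{u,0}/n}\,C(0).$$
Both product formulas converge in $C^\infty$ jointly in $(u,z)$. This is the usual convergence of Euler schemes, applied to the differential equation and to its variational equations of every order. Hence $C\in\mathcal R$. ∎

## 4. Renewing a horseshoe

We use charts of $N$ with range $\mathbb R^2\times\mathbb R^{k-2}$ and coordinates $(x,y)$. When $k=2$ the variable $y$ is absent.

**Definition.** Let $m\ge2$. An *$m$-horseshoe* for $F\in G$ consists of:

- such a chart, and an open ball $B\subset\mathbb R^{k-2}$ centred at $0$;
- an alphabet $\mathcal A$ of size $m$;
- affine maps $\Phi_e$ of $\mathbb R^2$, for $e\in\mathcal A$, with a common linear part $M\in SL_2(\mathbb R)$ of trace greater than $2$;
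- bounded convex open sets $U_e\subset\mathbb R^2$ with disjoint closures.

We require two conditions.

**(H1)** $F(x,y)=(\Phi_ex,y)$ on $\overline U_e\times\overline B$.

**(H2)** For each $\omega\in\mathcal A^{\mathbb Z}$, the bounded solution $(x_j(\omega))_{j\in\mathbb Z}$ of $x_{j+1}=\Phi_{\omega_j}x_j$ satisfies $x_j\in U_{\omega_j}$ for all $j$.

The bounded solution exists, is unique, and has $x_0(\omega)$ continuous in $\omega$, because $M$ is hyperbolic. Put
$$\pi(\omega)=(x_0(\omega),0),\qquad \Lambda=\pi(\mathcal A^{\mathbb Z}),\qquad U=\bigcup_eU_e,\qquad Q=\overline U\times\overline B .$$
Then $\pi$ conjugates the full shift to $F|_\Lambda$, so $h_{\rm top}(F)\ge\log m$. The set of points whose whole orbit stays in $Q$ is $x_0(\mathcal A^{\mathbb Z})\times\overline B$. On it, $F$ is the product of the shift and the identity.

The horseshoe is *sealed* if two further conditions hold.

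**(H3)** $\Lambda$ has an open neighbourhood $V_0\subset U\times B$ such that, whenever $n\ge0$ and $z,F^nz\in V_0$, we have $F^jz\in U\times B$ for all $0\le j\le n$.

**(H4)** $h_{\rm top}(F)=\log m$.

**Lemma 2 (sealing).** *Suppose $\widetilde F\in G$ has an $m$-horseshoe and is the identity outside a compact set $W$ with connected complement. Suppose $\psi$ is a smooth function without critical points on a neighbourhood of $W$, and $\psi\circ\widetilde F=\psi$ on $W$. Let $O\subset N\setminus W$ be nonempty and open.*

*Then there are a finite set $S\subset O$ and a vector field $Z$ vanishing on $Q\cup S$ with the following property. For every $\eta>0$, the same data form a sealed $m$-horseshoe for $F=\widetilde Fe^{\eta Z}$, and every $F$-invariant probability measure is supported in $Q\cup S$.*

*Proof.* Choose a Morse function $\Psi$ on $N$ that agrees with $\psi$ near $W$. Its critical set $S$ is a finite subset of the connected manifold $N\setminus W$. After composing $\Psi$ with a diffeomorphism compactly supported in $N\setminus W$, we may assume $S\subset O$. We have $\Psi\circ\widetilde F=\Psi$ on all of $N$.

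Let $\chi\ge0$ be a smooth function with zero set $Q$, and put $Z=\chi\nabla\Psi$. Then $F=\widetilde F$ on $Q$, the points of $S$ are fixed by $F$, and
$$\Psi(Fz)\ge\Psi(z),\quad\text{with equality exactly when }z\in Q\cup S. \tag{1}$$
Integrating (1) shows that every invariant measure is supported in $Q\cup S$. Its support is invariant, so it lies in $(x_0(\mathcal A^{\mathbb Z})\times\overline B)\cup S$. The variational principle gives (H4).

Suppose (H3) fails. Then there are orbit segments $z_i,\dots,F^{n_i}z_i$ that leave $U\times B$ and whose endpoints approach $\Lambda$. Let $j_i$ be the first exit time. Passing to a subsequence, $F^{j_i}z_i\to z_*\notin U\times B$. Since $\Lambda$ is invariant and $z_*\notin\Lambda$, both $j_i$ and $n_i-j_i$ tend to infinity.

The function $\Psi$ is constant on $\Lambda$, by (1) and transitivity of the shift. So its total increase along the segments tends to zero. By (1), the whole orbit of $z_*$ lies in $Q\cup S$.

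The coordinate $y$ is conserved up to the first exit. Therefore $F^{-1}z_*$ lies in $Q$ and has $y=0$. Since $S$ consists of fixed points, the whole orbit of $z_*$ lies in $Q$ and has $y=0$. Thus $z_*\in\Lambda$, a contradiction. ∎

**Lemma 3.** *For every $m\ge2$, some $F\in G$ has an $m$-horseshoe, which is sealed if $k\ge3$.*

*Proof.* Put $\lambda=5m$. For $e=0,\dots,m-1$, let
$$\Phi_e(a,b)=\big(\lambda(a-e/m),\,e/m+b/\lambda\big),\qquad U_e=\{|a-e/m|<2/\lambda,\ |b|<2\}.$$
Summing geometric series shows that both coordinates of every bounded solution lie in $[0,2)$. This gives (H2).

The rectangles $\overline U_e$ are disjoint, and so are their images. By the disc theorem there is a compactly supported isotopy $(g_\tau)$ of $\mathbb R^2$ with $g_0=\mathrm{id}$ and $g_1=\Phi_e$ on each $\overline U_e$. For $k=2$, take $F=g_1$ in a chart.

For $k\ge3$, put $\widetilde F(x,y)=(g_{\beta(y)}x,y)$, where $\beta$ is a bump function equal to $1$ on $\overline B$. Apply Lemma 2 with $W$ a large closed ball in the chart and $\psi=y_1$. ∎

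Given $F$ with an $m$-horseshoe, let $\nu$ be the image under $\pi$ of the uniform Bernoulli measure, and put
$$\mathcal E_T(z)=\frac1T\sum_{j=0}^{T-1}\delta_{F^jz}.$$

**Lemma 4 (renewal).** *Let $F$ have an $m$-horseshoe, sealed if $k\ge3$, and let $\varepsilon>0$. There are vector fields $\xi,\xi'$ such that, for every $\delta\in(0,1]$, there is $\gamma>0$ with the following property.*

*For every sufficiently large integer $T$ and every integer $m'$ with $2\le m'\le\gamma m^{2T}$, there is a vector field $Z$ such that, for every $\eta>0$, the maps*
$$K=F^{-T}e^{\delta\xi}F^T,\qquad F'=e^{\delta\xi'}Ke^{\eta Z}$$
*satisfy:*

**(a)** *$F'$ has an $m'$-horseshoe, which is sealed if $k\ge3$.*

**(b)** *If $k\ge3$ and $z$ lies in the support of an $F'$-invariant probability measure, then*
$$Z(z)=0,\qquad d(\mathcal E_T(z),\nu)<\varepsilon,\qquad d(\mathcal E_T(Kz),\nu)<\varepsilon .$$

*Proof.* **The shears.** Fix a symbol $e_0$. After an affine change of the coordinate $x=(a,b)$, we may assume that $\Phi_{e_0}=M=\operatorname{diag}(\lambda,\lambda^{-1})$ with $\lambda>1$. The origin is then a fixed point in $\Lambda$.

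Choose $\rho>0$ so small that, for every $\omega$, the set
$$\{(x,y):|x-x_0(\omega)|_\infty\le\rho,\ |y|\le2\rho\}$$
lies in $U_{\omega_0}\times B$ and within distance $\varepsilon/2$ of $\pi(\omega)$. Put $V=[-\rho,\rho]^2\times\{|y|\le\rho\}$. If $k\ge3$, require also that $V\subset V_0$.

Let $\chi$ be a smooth function supported in $\operatorname{int}V$ and equal to $1$ on $\frac12V$. Put $\xi=\chi a\,\partial_b$ and $\xi'=\chi b\,\partial_a$. Their flows preserve $V$ and the coordinate $y$. For $0<\delta\le1$ we have, on $\frac14V$,
$$e^{\delta\xi}(a,b,y)=(a,b+\delta a,y),\qquad e^{\delta\xi'}(a,b,y)=(a+\delta b,b,y).$$

**Good words.** Fix $\delta$, put $L=\lambda^T$, and assume $\delta L\ge4$. Extend a word $w=w_0\dots w_{T-1}$ by $e_0$ in both directions, and let $(x_j^w)$ be the corresponding bounded solution. Boundedness forces $x_0^w=(a_w,0)$ and $x_T^w=(0,b_w)$ for some numbers $a_w,b_w$. Let
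$$R_w=\{|a-a_w|\le\rho/L,\ |b|\le\rho\}.$$
For $x\in R_w$ and $0\le j\le T$, the $j$-th iterate of $x$ under the affine maps prescribed by $w$ differs from $x_j^w$ by $(\lambda^j(a-a_w),\lambda^{-j}b)$. This vector has sup norm at most $\rho$. Hence points of $R_w\times\{|y|\le2\rho\}$ have itinerary $w$ under $F$. In particular the $R_w$ are disjoint, and on $R_w\times\{|y|\le2\rho\}$,
$$F^T(a,b,y)=\big(L(a-a_w),\,b_w+b/L,\,y\big). \tag{2}$$

If $w$ begins and ends with $n_0$ copies of $e_0$, then $|a_w|,|b_w|\le C\lambda^{-n_0}$, where $C$ bounds the coordinates on $\Lambda$. Fix $n_0$, independently of $T$, so that this gives
$$|a_w|,\ |b_w|\le\delta\rho/20. \tag{3}$$
Call such a word *good* if also $d(\mathcal E_T(x_0^w,0),\nu)<\varepsilon/2$.

By Birkhoff's theorem, $\mathcal E_T(\pi\omega)\to\nu$ for Bernoulli-almost every $\omega$. By uniform continuity of $\pi$, changing $\omega$ outside the positions $n_0,\dots,T-n_0-1$ changes $\mathcal E_T(\pi\omega)$ by $o(1)$, uniformly in $\omega$. So for large $T$ there are at least $\frac12m^{T-2n_0}$ good words. By the choice of $\rho$,
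$$d(\mathcal E_T(z),\nu)<\varepsilon\quad\text{if $w$ is good and }z\in R_w\times\{|y|\le2\rho\}. \tag{4}$$

Put $\gamma=\frac14m^{-4n_0}$. Let $\mathcal A'$ be any set of $m'$ ordered pairs of good words.

**The new horseshoe.** For $e=(w,w')\in\mathcal A'$, define affine functions of $(a,b)$ by
$$s=L(a-a_w),\qquad t=L(b_w-b_{w'}+\delta s)+b .$$
Put
$$\Phi'_e(a,b)=(a_{w'}+s/L+\delta t,\ t),\qquad U'_e=\{|b|,|s|,|t|<\rho/4\},\qquad B'=\{|y|<\rho/4\}.$$
The linear part of $\Phi'_e$ is
$$\begin{pmatrix}1+\delta^2L^2&\delta\\ \delta L^2&1\end{pmatrix},$$
which has determinant $1$ and trace greater than $2$.

Let $z=(a,b,y)\in\overline{U'_e}\times\overline{B'}$. Then $(a,b)\in R_w$, and $F^Tz=(s,b_w+b/L,y)$ lies in $\frac14V$. The point $z'=(a_{w'}+s/L,t,y)$ lies in $R_{w'}\times\overline{B'}$ and in $\frac14V$. By (2),
$$F^Tz'=(s,\ b_w+b/L+\delta s,\ y)=e^{\delta\xi}F^Tz .$$
Thus $Kz=z'$, and $\widetilde F=e^{\delta\xi'}K$ satisfies (H1) for the new data. We have also shown that
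$$z\in R_w\times\overline{B'},\qquad Kz\in R_{w'}\times\overline{B'} . \tag{5}$$
It follows that the sets $\overline{U'_e}$ are disjoint.

To check (H2), take a sequence $(w_j,w_j')_{j\in\mathbb Z}$ in $\mathcal A'$. We seek the bounded solution in the form $x_j=(a_{w_j}+s_j/L,\ t_{j-1})$. The recurrence becomes
$$s_j=\frac{b_{w_j'}-b_{w_j}}\delta+\frac{t_j-t_{j-1}}{\delta L},\qquad
t_j=\frac{a_{w_{j+1}}-a_{w_j'}}\delta+\frac{s_{j+1}-s_j}{\delta L}.$$
The right-hand sides define a contraction of $\ell^\infty(\mathbb Z)^2$ with constant $2/(\delta L)\le\frac12$. By (3), its constant term has norm at most $\rho/10$. Its fixed point therefore has norm at most $\rho/5<\rho/4$. This proves (H2).

If $k=2$, take $Z=0$, and the proof is complete.

**Sealing.** Let $k\ge3$. The map $\widetilde F$ is the identity outside $W=V\cup F^{-T}V$. By (H3) and (H1) for $F$, we have $y\circ F^T=y$ on $V_0\cap F^{-T}V_0$. So the formulas
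$$\psi=y_1\ \text{ on }V_0,\qquad \psi=y_1\circ F^T\ \text{ on }F^{-T}V_0$$
define a smooth function without critical points near $W$. The map $e^{\delta\xi'}$ is supported in $V$ and preserves $y$ there. The map $K$ is supported in $F^{-T}V$ and preserves $y\circ F^T$ there. Hence both preserve $W$ and $\psi$.

Next we show that $N\setminus W$ is connected. By (H3), each point of $V\cap F^{-T}V$ has an itinerary in $\mathcal A^T$. The points with a given itinerary form a compact convex set, since $V$ and the $\overline U_e$ are convex and the branches are affine. So $V\cap F^{-T}V$ is a finite disjoint union of compact convex sets.

Both $V$ and $F^{-T}V$ are topological balls, and $k-2\ge1$. The Mayer–Vietoris sequence in Čech cohomology therefore gives $\check H^{k-1}(W;\mathbb Z/2)=0$. By duality, $H_1(N,N\setminus W;\mathbb Z/2)=0$. Since $N$ is connected, so is $N\setminus W$.

Finally, take a good word $w$ and put $O=\operatorname{int}R_w\times\{\rho<|y|<2\rho\}$. By (2), this set is disjoint from $W$. Lemma 2, applied to the new horseshoe of $\widetilde F$, gives $Z$ and proves (a).

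Let $z$ be as in (b). Then $Z(z)=0$. Moreover, either $z$ satisfies (5) for a pair of good words, or $z\in O$ and $Kz=z$. In both cases (4) gives the two estimates. ∎

## 5. The inductive step

Fix $h>0$ and put $m(q)=\lfloor e^{hq}\rfloor+1$. Thus $m(q)>e^{hq}$ and $q^{-1}\log m(q)\to h$.

A map $f\in\mathcal S$ is in *normal form of period $q$* if
$$f(\theta,z)=(\theta+p/q,A_\theta z),\qquad\gcd(p,q)=1,$$
and there is a compact interval $I\subset\mathbb T$ of length less than $1/q$ such that:

**(N1)** $A=\mathrm{id}$ on $I+j/q$ for $0<j<q$.

**(N2)** The interior of $I$ contains disjoint compact intervals $J_0<J_1<J_+<J_2<J_-$ on which $A$ takes the constant values $\mathrm{id},\mathrm{id},F,\mathrm{id},F^{-1}$ respectively.

**(N3)** $F$ has an $m(q)$-horseshoe, sealed if $k\ge3$.

Let $\theta_\pm$ be the midpoints of $J_\pm$. The two base orbits $\theta_\pm+\frac1q\mathbb Z$ are the *gates*. Let $\mathcal G(f)\subset\mathcal M(f)$ be the set of invariant measures supported over the gates.

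A *prepared map* is an element of $\mathcal S$ together with a conjugacy in $\mathcal S$ to a normal form. We transport $\mathcal G$ by this conjugacy. A prepared map of period $q$ satisfies
$$h_{\rm top}(f)\ge q^{-1}\log m(q)>h. \tag{6}$$

**Proposition 5.** *Fix any Riemannian metric on $\mathbb T\times N$. Let $f$ be prepared of period $q$. Let $\mathcal U$ be a neighbourhood of $f$ in $\mathcal S$, let $\mathcal C$ be a finite open cover of $\mathbb T\times N$, and let $\varepsilon>0$. There is a prepared map $f'\in\mathcal U$ of period $q'>q$ such that:*

**(a)** *For some $\theta_0$, every $f'$-orbit meets every member of $\mathcal C$ that meets $\{\theta_0\}\times N$.*

**(b)** *If $k\ge3$, then $\operatorname{diam}\mathcal G(f')<\varepsilon$.*

**(c)** *If $k\ge3$, then*
$$\operatorname{diam}\mathcal M(f')<\operatorname{diam}\mathcal G(f)+\varepsilon,\qquad h_{\rm top}(f')<q^{-1}\log m(q)+\varepsilon .$$

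*Proof.* Transporting all the data, including the metric, we may assume that $f$ is in normal form.

**Step 0: the perturbations.** Let $v\ge0$ be a smooth $1/q$-periodic function, and let $\varphi_v^t$ be the flow of $v\,\partial_\theta$. Let $P:\mathbb T\to G$ be smooth and equal to $\mathrm{id}$ outside $I$. Put
$$r_v(\theta)=\varphi_v^{1/q}(\theta)+p/q,\qquad f_{v,P}(\theta,z)=(r_v\theta,\ A_\theta P_\theta z).$$
There are $\ell$ and $\varepsilon_0$ such that $f_{v,P}\in\mathcal U$ whenever $\|v\|_\ell<\varepsilon_0$ and $\|P-\mathrm{id}\|_\ell<\varepsilon_0$. We call such $v$ and $P$ *small*. Whenever we change $v$ inside $I$, we make the same change on the translates of $I$.

Call $v$ *admissible* if $v>0$ and $n=\int_{\mathbb T}d\theta/v$ is an integer with $pn\equiv-1\pmod q$. In that case the flow time $t$, measured from the left endpoint of $I$, identifies $\mathbb T$ with $\mathbb R/n\mathbb Z$. In this coordinate $r_v$ is translation by the integer $p'=(pn+1)/q$, which is coprime to $n$. So $r_v$ is smoothly conjugate to the rotation by $p'/n$, and its orbits are the level sets of the clock $t\bmod1$.

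Suppose $v$ is changed on a subinterval of $\operatorname{int}I$ so that the travel time across it changes by an integer. Then $v$ remains admissible. The clock is unchanged outside that subinterval and its translates.

We need two observations.

**(O1)** Suppose the flow segment from $\theta$ to $\varphi_v^1\theta$ lies in $I$. By (N1),
$$f_{v,P}^j(\theta,z)=\big(\varphi_v^{j/q}\theta+jp/q,\ A_\theta P_\theta z\big),\qquad1\le j\le q .$$
Thus, for admissible $v$, an orbit crosses $I$ by visiting the points of its phase from left to right, once every $q$ iterates. During the crossing, only these visits affect the fibre coordinate.

**(O2)** Modulo $1/q$, the map $r_v$ is $\varphi_v^{1/q}$. For admissible $v$, an orbit therefore goes exactly once around $\mathbb R/\frac1q\mathbb Z$ in one period. Consequently, a change of $(v,P)$ on a subinterval of $\operatorname{int} I$ with integer delay alters the base orbit and its sequence of fibre maps only during the single crossing of that subinterval.

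**Step 1: a constant speed, and visits to $\mathcal C$.** Let $\theta_0$ be the midpoint of $J_0$. There are an interval $J\subset J_0$ around $\theta_0$ and nonempty open sets $O_1,\dots,O_l\subset N$ such that each member of $\mathcal C$ meeting $\{\theta_0\}\times N$ contains some $J\times O_i$.

Since $N$ is compact and $G$ is transitive, there is a finite set $G_0\subset G$ such that, for every $z$ and $i$, some element of $G_0$ sends $z$ into $O_i$. Choose a smooth $\Gamma:\mathbb T\to G$ that equals $\mathrm{id}$ outside a compact subset of $\operatorname{int}J$ and takes each value of $G_0$ on some subinterval of $J$.

Also choose smooth functions $\beta_\pm$ with values in $[0,1]$, supported in $\operatorname{int}J_\pm$, and equal to $1$ exactly at $\theta_\pm$.

Start with an admissible constant speed $v=c$ and with $P_\theta=\Gamma(\theta+c)\Gamma(\theta)^{-1}$. Admissible constants can be arbitrarily small. Fix $c$ so small that:

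- $P$ is small and supported in $\operatorname{int}J_0$;
- $3c$ is less than the length of each of the five intervals in (N2), each component of their complement in $I$, and each chosen interval of constancy of $\Gamma$;
- $c$ is below the thresholds of Lemma 1 for $(J_1,\ell,\varepsilon_0)$ and $(J_2,\ell,\varepsilon_0)$;
- $c(1+\|\beta_\pm\|_\ell)<\varepsilon_0$;
- there are points $a_\pm<b_\pm$ of phase zero such that the *windows* $a_\pm+c\widehat\Delta$ and $b_\pm+c\widehat\Delta$ lie in $\operatorname{int}J_\pm$, to the left and to the right of $\operatorname{supp}\beta_\pm$ respectively.

An orbit that enters $J_0$ with fibre coordinate $z$ has fibre coordinate $\Gamma(\theta)z$ at each visit $\theta$ of that crossing. It therefore meets every $J\times O_i$. We make no further changes on $J_0$, and the final speed will be admissible, so (a) will hold.

**Step 2: exact cancellation.** For $u\in\widehat\Delta$, the points
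$$a_++cu,\qquad b_++cu,\qquad a_-+cu,\qquad b_-+cu$$
occur in this cyclic order on the base orbit of phase $u$. They cut it into four *arcs*, the first of which starts at $a_++cu$. The second arc crosses $J_2$, and the fourth crosses $J_1$.

For $i=1,2$, choose a point $e_i$ of phase zero with $e_i+c\widehat\Delta\subset J_i$. On the arc that crosses $J_i$, let $X_i(u)$ be the composition of the fibre maps from the start of the arc to $e_i+cu$. Let $Y_i(u)$ be the composition from there to the end. Then $X_i,Y_i\in\mathcal P$.

Recall that $A=\mathrm{id}$ on $J_i$. By (O1) and (O2), after a modification on $J_i$ the composition along this arc becomes $Y_i(u)\operatorname{Hol}(u)X_i(u)$. Use Lemma 1 to make small modifications on $J_1$ and $J_2$ with holonomies $Y_i^{-1}X_i^{-1}$. Now, for every $u\in\Delta$, the compositions along the second and fourth arcs are the identity.

**Step 3: long passages through the gates.** On $J_\pm$ replace the speed by $c(1-s_\pm\beta_\pm)$, where $0\le s_\pm<1$. The travel time from $a_\pm$ to $b_\pm$ is an integer when $s_\pm=0$. It increases continuously to infinity as $s_\pm\to1$, because the smooth function $1-\beta_\pm$ has a zero.

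For each large integer $T$, choose $s_\pm$ so that both travel times equal $T$. The resulting speed $v_T$ is small and admissible, and the period of $r_{v_T}$ is
$$q'=2qT+\text{const}. \tag{7}$$
The first and third arcs have length $qT$, and the compositions along them are $F^T$ and $F^{-T}$. The other two arcs do not depend on $T$.

As $T\to\infty$, the functions $v_T$ decrease and converge smoothly to a function $v_\infty$ that vanishes exactly at the gates.

**Step 4: inserting the shears.** Let $\sigma_\pm$ be the uniform probability measures on the two gates. For probability measures $\mu_\pm$ on $N$, put
$$\Theta(\mu_+,\mu_-)=\tfrac12(\sigma_+\times\mu_++\sigma_-\times\mu_-).$$
Choose $\varepsilon_1>0$ such that
$$d(\mu_+,\nu),\,d(\mu_-,\nu)<\varepsilon_1\quad\Longrightarrow\quad d\big(\Theta(\mu_+,\mu_-),\Theta(\nu,\nu)\big)<\varepsilon/8. \tag{8}$$
Let $\xi,\xi'$ be given by Lemma 4 for $F$ and $\varepsilon_1$.

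Choose disjoint compact intervals $\Delta_0<\Delta_1<\Delta_+<\Delta_2<\Delta_-$ in $\operatorname{int}\Delta$. Choose smooth functions $\kappa_\pm$ with disjoint supports in $\operatorname{int}\Delta$, such that $\kappa_\pm=1$ on $\Delta_\pm$ and both vanish on $\Delta_0\cup\Delta_1\cup\Delta_2$. On three of the windows, where $P$ has so far been the identity, set
$$\begin{aligned}
P_{a_++cu}&=e^{\kappa_+(u)\eta Z-\kappa_-(u)\delta\xi'},\\
P_{b_++cu}&=e^{(\kappa_+(u)-\kappa_-(u))\delta\xi},\\
P_{b_-+cu}&=e^{\kappa_+(u)\delta\xi'-\kappa_-(u)\eta Z}.
\end{aligned}$$

The parameters are chosen in the following order.

1. Fix $\delta\in(0,1]$ so that the family $P_\infty$ obtained by putting $\eta Z=0$ is small. The windows do not depend on $T$, so neither does $\delta$. Lemma 4 now gives $\gamma$.
2. By (7) and $m(q)>e^{hq}$, we have $m(q')\le\gamma\,m(q)^{2T}$ for large $T$. Let $Z=Z_T$ be given by Lemma 4 with $m'=m(q')$.
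3. Choose $\eta=\eta_T>0$ so that $\eta_TZ_T\to0$ in $C^\infty$.

Call the resulting skew product $f_T$. Then $f_T\in\mathcal U$ for large $T$, and
$$f_T\longrightarrow f_\infty:=f_{v_\infty,P_\infty}\quad\text{in }C^\infty .$$
We show that $f'=f_T$ has the required properties for large $T$.

**Step 5: $f_T$ is prepared.** Put $I'=a_++c\Delta$. By Steps 2 and 3, the map $f_T^{q'}$ acts on the fibre over $a_++cu\in I'$ as
$$P_{b_-+cu}\,F^{-T}\,P_{b_++cu}\,F^T\,P_{a_++cu}. \tag{9}$$
This is the identity for $u\in\Delta_0\cup\Delta_1\cup\Delta_2$. In the notation of Lemma 4, it equals $e^{\delta\xi'}Ke^{\eta Z}=F'$ on $\Delta_+$. It equals $e^{-\eta Z}K^{-1}e^{-\delta\xi'}=(F')^{-1}$ on $\Delta_-$.

In the coordinate $t/q'$, the base map $r=r_{v_T}$ is a rotation of period $q'$, and $I'$ has length $1/(2q')$. For $\theta\in r^jI'$ with $0<j<q'$, let $C_\theta$ be the fibre map of $f_T^{q'-j}$ over $\theta$. Put $C=\mathrm{id}$ on $I'$. These intervals are disjoint and $G$ is smoothly path connected, so $C$ extends to a smooth map $\mathbb T\to G$.

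Conjugate by $(\theta,z)\mapsto(t(\theta)/q',C_\theta z)$. The fibre maps become the identity on $r^jI'$ for $0<j<q'$, and become (9) on $I'$. By Lemma 4(a), this is a normal form of period $q'$. Its gates are the orbits of the midpoints $\theta'_\pm$ of $a_++c\Delta_\pm$.

From now on assume $k\ge3$.

**Step 6: proof of (b).** The restriction of a measure in $\mathcal G(f_T)$ to either fibre $\{\theta'_\pm\}\times N$ is $F'$-invariant. So every measure in $\mathcal G(f_T)$ is an average of measures
$$\frac1{q'}\sum_{j=0}^{q'-1}\delta_{f_T^j(\theta'_\pm,z)}, \tag{10}$$
where $z$ lies in the support of an $F'$-invariant probability measure. We follow such an orbit through the first and third arcs.

Suppose it starts over $\theta'_+$. Since $Z(z)=0$, its fibre coordinates at the successive visits to $J_+$ on the first arc are $z,Fz,\dots,F^{T-1}z$. It begins the third arc at $e^{\delta\xi}F^Tz=F^TKz$. Its fibre coordinates at the visits to $J_-$ on that arc are therefore $F^TKz,\dots,FKz$.

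Suppose it starts over $\theta'_-$. Write $z=F'z_0$, where $z_0$ lies in the same support. Then $e^{-\delta\xi'}z=Kz_0$. Apart from the initial point, the fibre coordinates at the visits on the first arc are $FKz_0,\dots,F^{T-1}Kz_0$. On the third arc they are $F^Tz_0,\dots,Fz_0$.

Given any neighbourhoods of $\theta_\pm$, the number of these visits outside them is bounded independently of $T$, because $v_T\ge v_\infty$. The second and fourth arcs have bounded length. By (O1) and (7), the measure (10) is therefore within $o(1)$ of
$$\Theta\big(\mathcal E_T(z),\mathcal E_T(Kz)\big)\qquad\text{or}\qquad\Theta\big(\mathcal E_T(Kz_0),\mathcal E_T(z_0)\big)$$
respectively, uniformly in $z$ as $T\to\infty$.

By Lemma 4(b) and (8), for large $T$ every measure (10) is within $\varepsilon/4$ of $\Theta(\nu,\nu)$. By convexity, so is every element of $\mathcal G(f_T)$. This proves (b).

**Step 7: proof of (c).** We have $r_{v_\infty}^q=\varphi^1_{v_\infty}$, and $v_\infty$ vanishes exactly at the gates. Thus the recurrent points of $r_{v_\infty}$ are exactly the points of the gates. Over the gates, $f_\infty=f$. By Poincaré recurrence,
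$$\mathcal M(f_\infty)=\mathcal G(f).$$
The return maps over $\theta_\pm$ are $F^{\pm1}$, with return time $q$. The variational principle and (H4) give $h_{\rm top}(f_\infty)=q^{-1}\log m(q)$. Since $f_T\to f_\infty$, assertion (c) follows for large $T$ from (S1) and (S2). ∎

## 6. Proof of Theorems A and B

Take $F$ from Lemma 3 with $m=m(1)$. Choose a smooth loop $A:\mathbb T\to G$ that follows an isotopy from $\mathrm{id}$ to $F$ and back, and then one from $\mathrm{id}$ to $F^{-1}$ and back, pausing as required by (N2). Then $f_0(\theta,z)=(\theta,A_\theta z)$ is in normal form of period $q_0=1$. The loop is contractible, so $f_0$ is isotopic to the identity. Let $\mathcal U_0$ be the open subset of $\mathcal S$ consisting of maps isotopic to the identity.

Fix a complete metric on $\mathcal S$ and a Riemannian metric on $\mathbb T\times N$. For each $n\ge1$, fix a finite cover $\mathcal C_n$ of $\mathbb T\times N$ by open sets of diameter less than $1/n$.

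Suppose $f_{n-1}\in\mathcal U_{n-1}$ has been constructed. Apply Proposition 5 to $f_{n-1}$, $\mathcal U_{n-1}$, $\mathcal C_n$ and $\varepsilon=1/n$. We obtain a prepared map $f_n\in\mathcal U_{n-1}$ of period $q_n>q_{n-1}$, and a point $\theta_n$ as in part (a). In particular $q_n>n$. If $k\ge3$, then $\operatorname{diam}\mathcal G(f_n)<1/n$.

Choose an open neighbourhood $\mathcal U_n$ of $f_n$, of diameter less than $1/n$ and with $\overline{\mathcal U_n}\subset\mathcal U_{n-1}$, such that every $g\in\mathcal U_n$ has the following properties.

1. The base map of $g$ has no periodic point of period at most $n$.
2. Every $g$-orbit meets every member of $\mathcal C_n$ that meets $\{\theta_n\}\times N$.
3. If $k\ge3$ and $n\ge2$, then
$$\operatorname{diam}\mathcal M(g)<\frac2{n-1},\qquad h_{\rm top}(g)<\frac{\log m(q_{n-1})}{q_{n-1}}+\frac1n .$$

This is possible because $f_n$ has these properties and they are open. The first is open by compactness of the circle, and the others by (S1)–(S3).

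The sequence $f_n$ converges to a diffeomorphism $f\in\bigcap_n\mathcal U_n$. In particular $f$ is isotopic to the identity.

**Minimality.** By property 1, the base map of $f$ has no periodic points. It is smooth, so it is minimal by Denjoy's theorem. Let $X$ be a nonempty closed $f$-invariant set. By property 2, every point of $\{\theta_n\}\times N$ lies within $1/n$ of $X$. Hence $X$ contains the whole fibre over any accumulation point of $(\theta_n)$. By invariance it contains the fibres over a dense subset of $\mathbb T$. So $X=\mathbb T\times N$.

**Positive entropy.** By (S1) and (6),
$$h_{\rm top}(f)\ge\limsup_{n\to\infty}h_{\rm top}(f_n)\ge h .$$
This completes the proof of Theorem B.

**Unique ergodicity and the value of the entropy.** Let $k\ge3$. Letting $n\to\infty$ in property 3 gives $\operatorname{diam}\mathcal M(f)=0$ and $h_{\rm top}(f)\le h$. Thus $f$ is strictly ergodic and $h_{\rm top}(f)=h$. This completes the proof of Theorem A. ∎
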